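# Breuil's functor and the completed cohomology of unitary groups in three variables

Claude

*Autonomous unpublished manuscript*

**Contents**

0. Notation and conventions
1. Function theory on Banach–Colmez spaces
2. Whittaker sheaves
3. Picard modular surfaces
4. A Casselman–Shalika formula
5. Definite unitary groups

References

Completed cohomology attaches admissible Banach space representations of $p$-adic groups to global Galois representations. Emerton's memoir [Em1] provides the framework for studying them, and ties them to smooth representations in characteristic $p$ [Em1, §6.5]. The main question about them is how they reflect the local Galois representation at $p$. For $\mathrm{GL}_2(\mathbb Q_p)$, Colmez's functor recovers that representation [Co, Em2].

For $\mathrm{GL}_n(K)$, Breuil [Br] has constructed an extension $V$ of Colmez's functor, with values in representations of $\mathrm{Gal}(\overline{\mathbb Q}_p/\mathbb Q_p)$. Building on [BH], Breuil, Herzig, Hu, Morra and Schraen have used it to formulate a local-global compatibility conjecture [BHHMS1, conj. 2.1.3.1]. Let $K$ be unramified, and let $\pi$ be a non-zero mod $p$ Hecke eigenspace on a definite unitary group, attached to an absolutely irreducible global Galois representation with local restriction $\bar\rho$. The conjecture asserts that, up to twist,
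$$V(\pi)\cong \mathrm{ind}_K^{\otimes\mathbb Q_p}\Big(\bigotimes_{i=1}^{n-1}\wedge^i\bar\rho\Big)^{\oplus m}\quad\text{for some integer } m\ge1, \tag{$*$}$$
where $\mathrm{ind}^\otimes$ denotes tensor induction. Many cases are known when $n=2$ [Em2, BHHMS1]. For $n\ge3$, the only evidence that we know of comes from parabolically induced representations.

In this paper we compute $V(\pi)$ for $n=3$, up to a multiplicity space, and deduce that **the conjecture is false**. The nine-dimensional representation $\bar\rho\otimes\wedge^2\bar\rho$ has to be replaced by an eight-dimensional one.

Here is the precise statement. Let $p$ be odd, let $L$ be a CM field with maximal totally real subfield $L^+\ne\mathbb Q$, and let $v\mid p$ be a place of $L^+$ that splits in $L$. Put $K=L^+_v$; it may be $\mathbb Q_p$, and it may be ramified. Let $\mathbf U$ be the unitary group of a totally definite three-dimensional hermitian space over $L$. Let $\mathbb F$ be a finite field of characteristic $p$. For a level $U^v$ away from $v$, let $S(U^v)$ be the space of locally constant $\mathbb F$-valued functions on $\mathbf U(L^+)\backslash\mathbf U(\mathbb A_f)/U^v$. An absolutely irreducible representation $\bar r:G_L\to \mathrm{GL}_3(\mathbb F)$ determines a maximal ideal $\mathfrak m$ of the Hecke algebra, and hence a representation $S(U^v)[\mathfrak m]$ of $\mathrm{GL}_3(K)$. Write $\bar\rho$ for the restriction of $\bar r$ to a place above $v$. We assume:

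(a) some element of $G_{L(\zeta_p)}$ has three distinct eigenvalues in $\bar r$;

(b) for some $h\in G_{L^+}\setminus G_L$, the matrix $\bar r(h^2)$ has at least two distinct eigenvalues;

(c) $\dim\mathrm{Hom}(\bar\rho,\bar\rho\otimes\eta)\le1$ for every character $\eta$.

Conditions (a) and (b) are large image conditions. Condition (c) holds whenever $\bar\rho$ is absolutely irreducible, and for many non-split $\bar\rho$. We prove (theorem 5.1.2) that
$$V\big(S(U^v)[\mathfrak m]\big)\cong \mathrm{ind}_K^{\otimes\mathbb Q_p}(\mathrm{ad}^0\bar\rho)\otimes\eta\otimes M.$$
Here $\mathrm{ad}^0$ denotes the endomorphisms of trace zero, $\eta$ is a character, and $M$ is a vector space with trivial Galois action. For unramified $K$ this is incompatible with $(*)$, whatever $M$ may be (corollary 5.2.1). In subsection 5.2 we give explicit examples in which the hypotheses hold and $M\neq0$. We do not prove that $M$ is non-zero in general, nor that it is finite dimensional.

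The discrepancy has a geometric explanation. Breuil's functor is a kind of Whittaker functional, formed with a character of the upper unipotent group that takes values in a perfectoid field. Up to the action of the torus, such characters are parameterised by pairs of divisors of degree $[K:\mathbb Q_p]$ on the Fargues–Fontaine curve, one divisor for each simple root. Letting the character vary produces a sheaf. Where the two divisors are disjoint, its stalk is a tensor product of fundamental representations, as $(*)$ suggests. Where they meet, the stalk drops to the Cartan product, as in the Casselman–Shalika formula. Breuil's functor is the restriction of this sheaf to a curve along which the two divisors are *equal*. For general $n$ we therefore expect, but do not prove, that $\bigotimes_i\wedge^i\bar\rho$ should be replaced by the Weyl module of highest weight $(n-1,\dots,1,0)$, of dimension $2^{n(n-1)/2}$.

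Our computation is modelled on the theory of Whittaker sheaves over a global curve, due to Drinfeld, Laumon, and Frenkel, Gaitsgory and Vilonen [Dr, La, FGV]. The geometric input is the Igusa stack of [DHKZ]. Divisors on the Fargues–Fontaine curve were brought into the mod $p$ theory of $\mathrm{GL}_2(K)$ in [BHHMS2] and [BHHKMSS]. The relation between the conjectures of [BHHMS1] and Zábrádi's multivariable version of $V$ is examined by Marquis [Ma].

The paper is arranged as follows. Section 1 contains the function theory that we need. In section 2 we attach a sheaf to any smooth representation, and recover Breuil's functor from it. In section 3 we stratify a Picard modular surface of infinite level by Bruhat cells, and show that the contribution of each cell has a symmetry. In section 4 we use these symmetries to compute the sheaf. In section 5 we pass to definite unitary groups.

## 0. Notation and conventions

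**(0.1)** We write $d=[K:\mathbb Q_p]$ and $\Gamma=\mathrm{Gal}(\overline K/K)$, and let $q$ be the cardinality of the residue field. We put $G=\mathrm{GL}_3(K)$, with diagonal torus $T$ and upper unipotent subgroup $N$. Set
$$\xi(c)=\mathrm{diag}(c^2,c,1),\qquad N_0=N\cap \mathrm{GL}_3(\mathcal O_K),\qquad N_m=\xi(p)^{-m}N_0\,\xi(p)^m.$$
The groups $N_m$ exhaust $N$.

**(0.2)** Perfectoid spaces are over $\overline{\mathbb F}_p$, and $S=\mathrm{Spa}(R,R^+)$ denotes an affinoid one. We use the language of diamonds [Sc2]. The letter $C$ denotes an algebraically closed, spherically complete field over $\overline{\mathbb F}_p$ with value group $\mathbb R_{>0}$. Every geometric point is dominated by a point with values in such a field, and we enlarge $C$ freely.

**(0.3)** Let $Z_m$ be the sheaf of global sections of $\mathcal O(m)$ on the Fargues–Fontaine curve of $K$. Put $Z=Z_1$, $Z^\times=Z\setminus\{0\}$ and $\mathrm{Div}=Z^\times/K^\times$. We recall the following facts from [FS, ch. II and §IV.7].

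The group $Z$ is the universal cover of the Lubin–Tate group. It is a perfectoid open unit disc on which translations are isometries, and $|at|=|t|^{q^{\mathrm{ord}(a)}}$ for $a\in K^\times$. A point $t\in Z^\times(S)$ determines an untilt $S^\sharp$ over the maximal abelian extension of $K$, and $Z_S/Kt$ is the affine line over $S^\sharp$.

Smooth representations of $\Gamma$ define sheaves on $\mathrm{Div}$. We write $\rho(z)$ for the fibre at $z$ of the sheaf defined by $\rho$. The cover of $\mathrm{Div}$ attached to a finite extension $K'$ is the space $\mathrm{Div}$ formed for $K'$. In particular, all its powers are connected after base change to $C$.

**(0.4)** The sections of $\mathcal O(1)$ on the curve of $\mathbb Q_p$ form the group $1+\mathcal O^{\circ\circ}$. This line bundle pulls back to $\mathcal O(d)$ on the curve of $K$, so the trace gives a homomorphism
$$\psi:Z_d\to1+\mathcal O^{\circ\circ}.$$
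A point $x$ of $Z_d$ is determined by the character $a\mapsto\psi(ax)$ of $K$. Passage from bundles of positive slope to their sheaves of sections is fully faithful [AL]. Hence every homomorphism $Z_C\to1+\mathcal O^{\circ\circ}$ has the form $b\mapsto\psi(wb)$ with $w\in Z_{d-1}(C)$.

For $x=(x_1,x_2)\in Z_d^2$ we define a character of $N$ by
$$\psi_x(n)=\psi(n_{12}x_1+n_{23}x_2).$$

**(0.5)** A v-sheaf is *finitary* if it takes cofiltered limits of affinoid perfectoid spaces to direct limits. The stalks of such a sheaf are its values at geometric points. In particular, a section at a $C$-point of a polydisc extends to a smaller polydisc about that point, uniquely up to further shrinking.

We write $\mathbb D=\mathcal O/\mathcal O^{\circ\circ}$. This sheaf is finitary, does not depend on $R^+$, and is acyclic on affinoid perfectoid spaces. Frobenius acts on it bijectively. If $Y$ is a quasi-compact and quasi-separated diamond over $C$, and $S$ lies over $C$, then
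$$H^i(Y_S,\mathbb D)=H^i(Y,\mathbb D)\otimes_{\mathcal O_C}R^+.$$
If $Y$ is smooth and proper over an untilt of $C$, then
$$H^i(Y,\mathbb D)=H^i(Y,\mathbb F_p)\otimes\mathbb D(C).$$
This is the primitive comparison theorem [Sc1], which becomes an actual isomorphism after tensoring with $C^{\circ\circ}$.

A *twist* of $\mathbb D$ is the form of $\mathbb D$ defined by a torsor under $1+\mathcal O^{\circ\circ}$. Tensor products of $\mathbb F$-vector spaces with $\mathbb D$ are taken over $\mathbb F_p$.

## 1. Function theory on Banach–Colmez spaces

**(1.1)** This subsection contains two constancy lemmas. By a *collision locus* in $(Z^\times)^r_C$ or $\mathrm{Div}^r_C$ we mean the locus where two given coordinates define the same point of $\mathrm{Div}$, or where one given coordinate defines a given $C$-point of $\mathrm{Div}$.

**Lemma 1.1.1.** *Let $j$ be the inclusion of the complement of finitely many collision loci. Let $A$ and $A'$ be representations of a finite quotient of $\Gamma^r$, of any dimension, regarded as sheaves.*

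*(i) We have $j_*j^*A=A$ on the étale site of $(Z^\times)^r_C$ or of $\mathrm{Div}^r_C$.*

*(ii) On $\mathrm{Div}_C^r$, the morphisms $j^*A\to j^*A'$ are the $\Gamma^r$-equivariant maps $A\to A'$.*

*Proof.* The complement of the collision loci in a closed polydisc in $(Z^\times)^r_C$ is non-empty and connected. This follows by induction on $r$. Indeed, forgetting the last coordinate is an open map, and its geometric fibres are closed discs with a compact set of classical points removed.

For an extension $C'/C$, the maps $(Z^\times)^r_{C'}\to(Z^\times)^r_C\to\mathrm{Div}^r_C$ are open, and remain so after étale base change. Thus every point has arbitrarily small étale neighbourhoods in which the complement of the collision loci is non-empty and connected. This proves (i). Part (ii) follows from (i) and the connectedness recalled in (0.3). $\square$

**Lemma 1.1.2.** *Let $Q$ be a torsion $\mathcal O_C$-module with a Frobenius-semilinear bijection $\varphi$. For every complete algebraically closed extension $C'/C$,*
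$$(Q\otimes_{\mathcal O_C}\mathcal O_{C'})^{\varphi=1}=Q^{\varphi=1}.$$

*Proof.* Let $s$ be an invariant element. Its annihilator is non-zero and stable under $p$-th roots, so it contains $C^{\circ\circ}$.

By our assumptions on $C$, every finite dimensional $C$-subspace of $C'$ has an orthonormal basis. Thus $\mathcal O_{C'}$ is a direct limit of finite free $\mathcal O_C$-modules with split transition maps. It follows that $s\in Q[C^{\circ\circ}]\otimes_k k'$, where $k$ and $k'$ are the residue fields.

The smallest $k$-subspace $Q_0$ with $s\in Q_0\otimes_k k'$ is finite dimensional and $\varphi$-stable. By Lang's theorem it has an invariant basis, and so $s\in Q_0^{\varphi=1}$. $\square$

**(1.2)** We now consider cohomology with compact supports. Let $Y$ be a locally spatial diamond, partially proper and of finite transcendence degree over $S$. We let $R\Gamma_c(Y,-)$ be the derived functor of sections with quasi-compact support. Letting $S$ vary gives a complex of sheaves, whose stalks are computed over the strict localisations of $S$.

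Suppose that $Y\to\mathcal Y$ is a torsor over a v-stack $\mathcal Y$, under a power $N'$ of $N$. We define
$$R\Gamma_c(\mathcal Y,\mathcal F)=\varinjlim_m R\Gamma\big(N'_m,R\Gamma_c(Y,\mathcal F)\big),$$
the transition maps being corestrictions.

**Lemma 1.2.1.** *This complex is canonically independent of the torsor $Y$.*

*Proof.* Suppose first that $\mathcal Y$ is itself a diamond of the kind considered. The maps $f_m:Y/N'_m\to\mathcal Y$ are étale [Sc2, lem. 10.13] and partially proper. The $m$-th term of the limit is therefore $R\Gamma_c(\mathcal Y,f_{m!}f_m^*\mathcal F)$. The stalks of $f_{m!}\mathbb F_p$ are the spaces $\mathbb F_p[N'/N'_m]$, whose direct limit is $\mathbb F_p$. Hence we recover the usual $R\Gamma_c(\mathcal Y,\mathcal F)$.

In general, the fibre product of two torsors over $\mathcal Y$ is a torsor over each of them, and we apply the first case twice. $\square$

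By an *affine bundle* we mean the complement of a hyperplane in a projective bundle, over the untilt defined by some $t\in Z^\times(S)$.

**Lemma 1.2.2.** *Let $f:\mathcal Y'\to\mathcal Y$ be an affine bundle of relative dimension $r$, and let $\mathbb D'$ be a twist of $\mathbb D$ on $\mathcal Y$. Then the trace is an isomorphism*
$$R\Gamma_c(\mathcal Y',\mathbb D')\cong R\Gamma_c(\mathcal Y,\mathbb D')(-r)[-2r].$$

*Proof.* The projective bundle formula gives $Rf_!\mathbb F_p=\mathbb F_p(-r)[-2r]$. The map $Rf_!\mathbb F_p\otimes\mathbb D'\to Rf_!\mathbb D'$ is an isomorphism on stalks, by primitive comparison for $\mathbb P^r$ and $\mathbb P^{r-1}$. $\square$

The Tate twist is trivial over $Z^\times$, and we fix a trivialisation. The group $K^\times$ acts on it through a character.

**Lemma 1.2.3.** *Let $t\in Z^\times(C)$, and let $g\in H^0(Z_C,\mathbb D)$ be killed by a non-zero element of $\mathcal O_C$. Suppose that translation by each element of $Kt$ multiplies $g$ by a unit of $\mathcal O_C$. Then $u=\max(0,\log|g|)$ attains its maximum at the origin.*

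*Proof.* The function $u$ is a bounded function on the Berkovich open disc, invariant under $Kt$. On each closed disc it has the form $\max(0,p^{-e}\log|P|)$ for some polynomial $P$. Consider the path of Gauss points running outwards from the origin, parameterised by the logarithm of the radius. Along it $u$ is convex and non-decreasing. At each point of the path, the outgoing slope is at least the sum of the incoming slopes.

At the radius $r_m=|t|^{q^{-m}}$, where $m\in\mathbb Z$, there are $q$ incoming directions that meet $Kt$. Translation by $Kt$ permutes them transitively. Hence the slope is multiplied by at least $q$ on passing $r_m$. The lengths of the successive intervals $[\log r_m,\log r_{m+1}]$ are divided by exactly $q$. A positive slope would therefore make $u$ unbounded.

So $u$ is constant along the path. Its value at a Gauss point is its maximum on the corresponding disc, and the lemma follows. $\square$

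**Proposition 1.2.4.** *Let $t\in Z^\times(C)$ and $x\in Z_d(C)$. Let $\mathbb D_x$ be the twist of $\mathbb D$ on $\mathbb A^1=Z_C/Kt$ defined by the character $at\mapsto\psi(ax)$. If $x\notin tZ_{d-1}(C)$, then $R\Gamma_c(\mathbb A^1,\mathbb D_x)=0$.*

*Proof.* Suppose that $Q=H^i_c(\mathbb A^1,\mathbb D_x)$ is non-zero. The complex in question is a direct limit of fibres of restriction maps between quasi-compact spaces. So after base change to $S$ its cohomology is $Q\otimes_{\mathcal O_C}R^+$. The group $Z(S)$ acts on this module by translation, functorially in $S$. The subgroup $Kt$ acts through the character $\theta(at)=\psi(\pm ax)$, the sign depending only on conventions.

We have $Q=C^{\circ\circ}Q$, since $\mathbb D$ is obtained by tensoring with the flat module $C^{\circ\circ}$. Since $C$ is spherically complete, $\mathbb D(C)$ is an injective cogenerator for $\mathcal O_C$-modules. We may therefore choose $s\in Q$ and $f:Q\to\mathbb D(C)$ such that $f(s)$ is represented by an element $c$ with $|c|>1$.

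Put $g(b)=(f\otimes1)(b\cdot s)$. By lemma 1.2.3 we have $|g|\le|c|$, so $e=g/c$ is a section of $\mathcal O^\circ/c^{-1}\mathcal O^{\circ\circ}$. Let $b'$ be any geometric point, and let $\tilde e$ be a lift of $e(b')$. The function
$$b\mapsto g(b+b')-\tilde e\,g(b)$$
satisfies the hypotheses of lemma 1.2.3 and vanishes at the origin. Hence $e(b+b')\equiv e(b)e(b')$ modulo $c^{-1}\mathcal O^\circ$.

It follows that $b\mapsto\lim_m e(p^{-m}b)^{p^m}$ is a homomorphism lifting $e$. It takes values in $1+\mathcal O^{\circ\circ}$, because $p^mb\to0$, and it restricts to $\theta$ on $Kt$. By (0.4) it has the form $b\mapsto\psi(wb)$. Thus $x=\pm tw$, contrary to hypothesis. $\square$

## 2. Whittaker sheaves

**(2.1)** Let $\pi$ be a smooth representation of $G$ over $\mathbb F$.

**Definition 2.1.1.** For $x\in Z_d(S)^2$ we put
$$\mathcal W_\pi(x)=\varinjlim_m\big(\pi\otimes\mathbb D(S)(\psi_x)\big)^{N_m},$$
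the transition maps being traces.

This is a finitary $T$-equivariant sheaf on $Z_d^2$. Frobenius on $\mathbb D$ carries $\mathcal W_\pi(x)$ to $\mathcal W_\pi(px)$, and $\xi(p)$ carries the latter back to $\mathcal W_\pi(x)$. We denote the composite by $\varphi$.

**Definition 2.1.2.** The *Whittaker sheaf* of $\pi$ is $\mathcal V_\pi=\mathcal W_\pi^{\varphi=1}$.

Its formation is left exact in $\pi$. Using the subgroup $T'\subset T$ of elements whose last entry is $1$, we descend $\mathcal V_\pi$ to the space of pairs of divisors of degree $d$. We write $\mathcal V_\pi(y;z)$ for its pull-back to $\mathrm{Div}^d\times\mathrm{Div}^d$. Here $y=(y_1,\dots,y_d)$ are the zeros of $x_1$, and $z=(z_1,\dots,z_d)$ are the zeros of $x_2$.

**Lemma 2.1.3.** *Let $S$ be a closed perfectoid polydisc over $C$, with a map to $Z_d^2$. A section of $\mathcal W_\pi$ over $S$ that vanishes at the Gauss point is zero.*

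*Proof.* The section vanishes at the Gauss point at some finite stage of the direct limit, and $\mathbb D(S)$ injects into the value of $\mathbb D$ at that point. $\square$

Note that the Gauss point of a polydisc in $(Z^\times)^r_C$ lies on no collision locus.

**(2.2)** We recall Breuil's functor [Br; BHHMS1, §2.1.1]. Let $\ell:N_0\to\mathbb Z_p$ be the map $n\mapsto\mathrm{Tr}_{K/\mathbb Q_p}(n_{12}+n_{23})$, rescaled by a power of $p$ so as to be surjective. Then $\Pi=\pi^{\ker\ell}$ is a torsion module over $\mathbb F[[\mathbb Z_p]]=\mathbb F[[X]]$. It carries an action of $\xi(\mathbb Z_p^\times)$, and the Hecke operator $F$ attached to $\xi(p)$, which satisfies $FX=X^pF$.

Call a submodule $P\subset\Pi$ *good* if it is finitely generated over $\mathbb F[[X]][F]$, is stable under $\xi(\mathbb Z_p^\times)$, and has $\dim P[X]<\infty$. For such a $P$, the space $P^\vee[1/X]$ is an étale $(\varphi,\Gamma)$-module for $\mathbb Q_p$. Up to a fixed twist, $V(\pi)$ is the direct limit of the duals of the corresponding Galois representations.

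A non-trivial element $\epsilon$ of $1+\mathcal O^{\circ\circ}$ defines the character $n\mapsto\epsilon^{\ell(n)}$. This is $\psi_{(x,x)}$, where $x$ is pulled back from the curve of $\mathbb Q_p$. We obtain a map from the space $\mathrm{Div}_{\mathbb Q_p}$ formed for $\mathbb Q_p$ to the space of pairs of divisors, which we call the *cyclotomic curve*. Along it the two divisors are equal. Each consists of the $d$ distinct points in a fibre of the étale cover $\mathrm{Div}\to\mathrm{Div}_{\mathbb Q_p}$.

**Proposition 2.2.1.** *The pull-back of $\mathcal V_\pi$ to the cyclotomic curve is the sheaf attached to $V(\pi)$, up to twist by a character independent of $\pi$.*

*Proof.* We compute at a geometric point $\epsilon\in1+C^{\circ\circ}$. The maps that we construct are defined in the same way in families. Put $\delta=(1+X)\otimes\epsilon-1$. The term $m=0$ in definition 2.1.1 is the kernel $W_0$ of $\delta$ on $\Pi\otimes\mathbb D(C)$.

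The operator $\xi(p)\otimes\mathrm{Frob}$ identifies each term of the direct limit with the preceding one. So $\mathcal W_\pi$ is the direct limit of $W_0$ under the operator
$$\varphi_0=\delta^{p-1}(F\otimes\mathrm{Frob}),$$
and $\mathcal V_\pi=W_0^{\varphi_0=1}$.

As $\delta$ is bijective on $\Pi\otimes C$, the snake lemma identifies $W_0$ with $\Pi\otimes_{\mathbb F_p[[X]]}C^{\circ\circ}$, where $1+X$ acts on $C$ by $\epsilon^{-1}$. This identification turns $\varphi_0$ into $F\otimes\mathrm{Frob}$. It is $\mathbb Z_p^\times$-equivariant up to a character. Thus
$$\mathcal V_\pi=\big(\Pi\otimes_{\mathbb F_p[[X]]}C^{\circ\circ}\big)^{F\otimes\mathrm{Frob}=1}.$$

We claim that every element $s$ of this space comes from a good submodule. Since $C^{\circ\circ}/X^r$ is free over $\mathbb F_p[X]/X^r$ for every $r$, there is a smallest $\mathbb F_p[[X]]$-submodule $P_0\subset\Pi$ with $s\in P_0\otimes C^{\circ\circ}$. It is finite. The invariance of $s$ gives $P_0\subset\mathbb F_p[[X]]FP_0$. Hence the modules $\mathbb F_p[[X]]F^mP_0$ increase with $m$. They have a bounded number of generators, so the kernel of $X$ on their union is finite dimensional. The $\mathbb F$-span of the finitely many $\xi(\mathbb Z_p^\times)$-translates of this union is good. This proves the claim.

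Now let $P$ be good. Its maximal divisible submodule has finite codimension, and $F\otimes\mathrm{Frob}$ is locally nilpotent on the tensor product of a finite module with $C^{\circ\circ}$. We may therefore replace $P$ by this divisible submodule. Write it as $D/D^+$, where $D^+$ is its $X$-adic Tate module and $D=D^+[1/X]$. The residue pairing identifies $D$, up to a fixed twist, with the $(\varphi,\Gamma)$-module dual to $P^\vee[1/X]$. In the exact sequence
$$0\to D^+\otimes C^{\circ\circ}\to D\otimes C\to (D/D^+)\otimes C^{\circ\circ}\to0,$$
the operator $F\otimes\mathrm{Frob}-1$ is bijective on the first term, by the geometric series. So the invariants of the last term are those of $D\otimes C$. These form the Galois representation attached to $D$. Passing to the limit over $P$ proves the proposition. $\square$

## 3. Picard modular surfaces

**(3.1)** From now on $\bar r$ is as in the introduction, and satisfies (a), (b) and (c). We may assume that it occurs in some $S(U^v)$, so that its conjugate is a twist of its dual. The Hecke algebra is generated by the spherical operators at the split places outside a finite set. As usual, enlarging this set changes neither localisations at $\mathfrak m$ nor $\mathfrak m$-torsion.

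Let $\mathbf U'$ be a unitary group in three variables with the same finite adelic points as $\mathbf U$, of signature $(2,1)$ at one real place and definite at the others. Its Shimura varieties $\mathrm{Sh}_U$ are projective surfaces over $L$. Fix a neat level $U^v$, and put
$$\mathrm{Sh}=\varprojlim_{U_v}\mathrm{Sh}_{U^vU_v},\qquad H=H^2(\mathrm{Sh}_{\overline L},\mathbb F)_{\mathfrak m}.$$
We shall use three known results.

**(3.1.1)** *We have $H^i(\mathrm{Sh}_{U^vU_v,\overline L},\mathbb F)_{\mathfrak m}=0$ for $i\ne2$.*

This is the theorem of Caraiani and Scholze, in the form [LTXZZ, prop. D.1.3]. It requires a split place $w$ at which the Satake parameters are distinct and no ratio of two of them equals the norm of $w$. Such a place exists by (a) and the Chebotarev density theorem.

**(3.1.2)** *We have $H[\mathfrak m]\cong r\otimes\pi$, where $r$ is a twist of $\bar r$ or of its dual, and $\pi$ is a smooth representation of $G$ with a central character.*

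Indeed, by (3.1.1) the localised integral cohomology is torsion free. Rationally it is a sum of the three-dimensional Galois representations attached to stable cusp forms [LR; LTXZZ, §3.2]. Since $\bar r$ is absolutely irreducible, the argument of [Sc3, §5] shows that it is the tensor product of the Galois representation over the Hecke algebra with a Hecke module. The centre acts on $H[\mathfrak m]$ by a character because the central Hecke operators at split places generate a dense subgroup of the relevant idèle class group.

**(3.1.3)** For $t\in Z^\times(S)$, let $\mathrm{Sh}_t$ be the base change of $\mathrm{Sh}$ to the untilt defined by $t$, via a place of $L$ above $v$. For a suitable choice of this place, the following holds.

*There is a v-stack $\mathrm{Ig}$ over $\overline{\mathbb F}_p$, equipped with Hecke correspondences and with a rank three vector bundle $\mathcal E$ on the Fargues–Fontaine curve, such that $\mathrm{Sh}_t$ classifies a point of $\mathrm{Ig}$ together with an injection $e:\mathcal O^3\to\mathcal E$ whose cokernel is a line bundle on the divisor of $t$. The group $G$ acts through $\mathcal O^3$. The resulting descent of the cohomology of $\mathrm{Sh}_t$ from $Z^\times$ to $\mathrm{Div}$ is the one given by the Galois action.*

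This is the fibre product formula [DHKZ, thm. I], after taking the quotient by the level at the other places above $p$. The last assertion follows from the triviality of the absolute Frobenius on the Igusa stack, which is one of the axioms of [Ki] verified in that theorem.

For the other place of $L$ above $v$, the same statement holds after composing the action of $G$ with the pinned outer automorphism of $\mathrm{GL}_3$. This automorphism preserves $N$ and $T$, and interchanges $x_1$ and $x_2$. The restrictions of $r$ to the two places are dual to one another up to twist. Thus every statement below has a *mirror image*, in which the two divisors are interchanged.

**(3.2)** On the divisor of $t$, the kernel of $e$ is a line in $\mathcal O^3$. For $i=1,2,3$, let $\mathrm{Sh}_{t,i}$ be the locus where this line lies in the span of the first $i$ basis vectors but not in that of the first $i-1$. Thus $\mathrm{Sh}_{t,3}$ is open and $\mathrm{Sh}_{t,1}$ is closed. For $x\in Z_d(S)^2$ put
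$$\mathcal C(t,x)=R\Gamma_c\big([\mathrm{Sh}_t/N],\mathbb F\otimes\mathbb D(\psi_x)\big).$$
Define $\mathcal C_i$ and $\mathcal C_{\ge2}$ in the same way, using $\mathrm{Sh}_{t,i}$ and $\mathrm{Sh}_{t,2}\cup\mathrm{Sh}_{t,3}$. There are exact triangles
$$\mathcal C_3\to\mathcal C_{\ge2}\to\mathcal C_2,\qquad \mathcal C_{\ge2}\to\mathcal C\to\mathcal C_1 .$$

The Hecke operators and $\varphi$ act on these complexes. So does the group $K^\times\times T$, compatibly with its action on $(t,x)$. Here $T$ acts on $\mathrm{Sh}$, while $c\in K^\times$ replaces $t$ by $ct$ and leaves $e$ unchanged.

By (0.5) and (3.1.1), we have $\mathcal H^2(\mathcal C)_{\mathfrak m}=\mathcal W_H(x)$, with $H$ varying as a sheaf in the variable $t$. For a sheaf $\mathcal F$ with the above actions, write
$$\mathcal F^\natural=\mathcal F_{\mathfrak m}[\mathfrak m]^{\varphi=1}.$$
This operation is left exact, and (3.1.2) gives $\mathcal H^2(\mathcal C)^\natural=r(t)\otimes\mathcal V_\pi(x)$.

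We say that one of these objects *depends only on* a function of $(t,x)$ if it is given with isomorphisms between its values at any two parameters where the function agrees. We require these to be functorial in $S$, transitive, and compatible with $\varphi$ and the Hecke operators. In particular, the isomorphism attached to two equal parameters is the identity.

**Proposition 3.2.1.** *(i) For $i=1,2$, the complex $\mathcal C_i$ vanishes at every geometric point where $x_i$ is not divisible by $t$.*

*(ii) The complex $\mathcal C_3(t,x)$ depends only on $(x_1,tx_2)$.*

*(iii) The cohomology of $\mathcal C_2(t,(x_1,tw))$ depends only on $(tx_1,w)$. The cohomology of $\mathcal C_1(t,(tw,x_2))$ depends only on $(w,x_2)$.*

*(iv) Apply two elements of $K^\times\times T$ to two parameters, in such a way that the relevant function continues to agree on them. This commutes with the isomorphisms of (ii) and (iii), up to a scalar and an element of the centre of $G$, both depending multiplicatively on the pair. In case (ii), if $T$ is replaced by $T'$ and the action of each $c\in K^\times$ is composed with the central element $c^{\pm1}$, for a suitable fixed sign, then it commutes exactly.*

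*Proof.* Let $\mathcal Y_i$ be the v-stack classifying a point of $\mathrm{Ig}$, a full flag in $\mathcal E$, and isomorphisms of its graded pieces $\mathcal L_1,\mathcal L_2,\mathcal L_3$ with $\mathcal O(1)$ in position $i$ and with $\mathcal O$ elsewhere. This stack does not involve $t$.

On $\mathrm{Sh}_{t,i}$, saturate the standard flag of $\mathcal O^3$ in $\mathcal E$. Identify the graded pieces so that the $i$-th basis vector maps to $t$ and the others map to $1$. We obtain
$$f_t:[\mathrm{Sh}_{t,i}/N]\to\mathcal Y_i\times S .$$
A point in a fibre of $f_t$ is a modification $\mathcal E'\subset\mathcal E$ of colength one at the divisor of $t$, which contains the $(i-1)$-st step of the flag but not the $i$-th. Indeed, such an $\mathcal E'$ has trivialised graded pieces, so its compatible trivialisations form a pro-étale $N$-torsor. Hence $f_t$ is an affine bundle of relative dimension $3-i$.

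Suppose given maps $u_j:\mathcal L_j\to\mathcal L_{j+1}(d)$ for $j=1,2$. They carry the two extensions of consecutive graded pieces to extensions of $\mathcal O$ by $\mathcal O(d)$. The splittings of the sum of these form a $Z_d$-torsor, and by means of $\psi$ we obtain a twist $\mathbb D_u$ on $\mathcal Y_i\times S$. The same construction, applied to $\mathcal E'$ and $x$, gives $\mathbb D(\psi_x)$.

The inclusion $\mathcal E'\subset\mathcal E$ induces morphisms between the two pairs of extensions. On graded pieces it is multiplication by $t$ in position $i$, and the identity elsewhere. It therefore identifies $\mathbb D(\psi_x)$ with $f_t^*\mathbb D_u$, where
$$u=(x_1,tx_2)\ \ (i=3),\qquad u=(tx_1,x_2/t)\ \ (i=2),\qquad u=(x_1/t,x_2)\ \ (i=1),$$
provided that the quotient by $t$ exists.

For $i=3$ the map $f_t$ is an isomorphism, so (ii) follows from lemma 1.2.1.

For (iii), let $(t,x)$ and $(t',x')$ give the same $u$. The fibre product of $f_t$ and $f_{t'}$ is an affine bundle over each of its factors. Applying lemma 1.2.2 to both projections gives the required isomorphism. Transitivity follows by considering a triple fibre product, since traces are compatible with composition and base change, and all the shifts are even.

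For (i), take the fibre product of $f_t$ with itself, and pull back $\mathbb D(\psi_x)$ from the first factor. By lemma 1.2.2, its cohomology is a shift of $\mathcal C_i(t,x)$. We show that its direct image with compact supports under the second projection vanishes. A geometric fibre of this projection is a fibre of $f_t$. Split the extension of $\mathcal L_{i+1}=\mathcal O$ by $\mathcal L_i=\mathcal O(1)$. The $i$-th and $(i+1)$-st basis vectors then have the form $(t,0)$ and $(b,1)$, with $b\in Z$ well defined modulo $Kt$. This makes the fibre an affine bundle over $Z/Kt$. The other term in the definition of $\mathbb D(\psi_x)$ is constant along the fibre. So our sheaf is pulled back from the sheaf $\mathbb D_{x_i}$ on $Z/Kt$, and lemma 1.2.2 and proposition 1.2.4 give the vanishing.

Finally, $T$ acts on $\mathcal Y_i$ by rescaling the graded pieces. The maps $f_t$ are equivariant for the homomorphism $K^\times\times T\to T$ that multiplies the $i$-th entry by $c^{\pm1}$. Two elements as in (iv) have images in $T$ that differ by a central element. The only scalar comes from the Tate twist, which is absent for $i=3$. This proves (iv). $\square$

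## 4. A Casselman–Shalika formula

**(4.1)** In this section we compute $\mathcal V=\mathcal V_\pi$, for $\pi$ as in (3.1.2). We work over $C$. We pull back the complexes of subsection 3.2 to $(Z^\times)^{2d+1}$ by setting
$$t=t_0,\qquad x_1=s_1\cdots s_d,\qquad x_2=t_1\cdots t_d .$$
We write $y_i$ and $z_i$ for the images of $s_i$ and $t_i$ in $\mathrm{Div}$.

Normalise the action of $K^\times$ as in the last sentence of proposition 3.2.1. Since $\pi$ has a central character, this only twists $r$. So
$$\mathcal H^2(\mathcal C)^\natural=\rho(z_0)\otimes\mathcal V(y;z_1,\dots,z_d),$$
where $\rho$ is a twist of $\bar\rho$ or of its dual. The mirror image construction gives a twist $\rho'$ of $\rho^\vee$. By (c), both $\rho$ and $\rho'$ have only scalar endomorphisms.

By proposition 3.2.1 (ii), the complex $\mathcal C_3$ is equivariant for the permutations of $t_0,\dots,t_d$. We let $\sigma$ denote the transposition of $t_0$ and $t_1$.

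**Proposition 4.1.1.** *There is a vector space $M$, and an injection of sheaves on $\mathrm{Div}_C^{2d}$*
$$\kappa:\mathcal V\to\rho'^{\,\boxtimes d}\boxtimes\rho^{\boxtimes d}\otimes M,$$
*which is an isomorphism where the $2d$ points are distinct.*

*Proof.* By proposition 3.2.1 (i), the map $\mathcal C_3\to\mathcal C$ is an isomorphism where $z_0$ is distinct from all the other points. So where all $2d+1$ points are distinct, $\sigma$ induces an isomorphism
$$\rho(z_0)\otimes\mathcal V(y;z_1,z_2,\dots)\cong\rho(z_1)\otimes\mathcal V(y;z_0,z_2,\dots).$$
There is a mirror image isomorphism for the points $y_i$.

Fix $2d$ distinct $C$-points, and use these isomorphisms to exchange the variable points for the fixed ones, one at a time. On the open set where all $4d$ points are distinct we obtain
$$\mathcal V^{\oplus 3^{2d}}\cong\rho'^{\,\boxtimes d}\boxtimes\rho^{\boxtimes d}\otimes M_0 .$$
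Here $M_0$ is the value of $\mathcal V$ at the fixed points. It is a constant sheaf, by lemma 1.1.2.

By lemma 1.1.1 (ii), every endomorphism of the right-hand side comes from an endomorphism of $M_0$. Applying this to a projector, we find that $\mathcal V$ has the stated form on this open set. As the fixed points vary, these open sets cover the locus of distinct points. By the same lemma the identifications differ by constant maps on overlaps, so they may be normalised to glue.

The resulting isomorphism extends to a morphism $\kappa$ by lemma 1.1.1 (i). It is injective by lemma 2.1.3. $\square$

We regard $\mathcal V$ as a subsheaf by means of $\kappa$. Lemma 1.1.2 shows that $M$ is unchanged when $C$ is enlarged.

By lemma 1.1.1 (ii), a permutation of $z_0,\dots,z_d$ acts on $\rho'^{\,\boxtimes d}\boxtimes\rho^{\boxtimes(d+1)}\otimes M$ by permuting the factors and applying an automorphism of $M$. We write $a$ for the involution of $M$ attached to $\sigma$.

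**(4.2)** The closed cell gives a lower bound for $\mathcal V$ at a point where the two divisors meet.

**Lemma 4.2.1.** *There is a character $\chi$ of $\Gamma$ with the following property. Fix $C$-points $y_2,\dots,y_d,z_1,\dots,z_d$, with $z_1$ distinct from the others, and let $y_1=z_0=w$ vary in $\mathrm{Div}_C$. Then $\mathcal C\to\mathcal C_1$ induces a morphism*
$$\alpha:\rho(w)\otimes\mathcal V(w,y_2,\dots;z_1,z_2,\dots)\to\chi(w)\otimes Q$$
*on $\mathrm{Div}_C$, where $Q$ is a constant sheaf. At any $w$ distinct from the fixed points, its kernel is*
$$\sigma\big(\rho(z_1)\otimes\mathcal V(w,y_2,\dots;w,z_2,\dots)\big).$$

*Proof.* By proposition 3.2.1 (iii), the sheaf $\mathcal H^2(\mathcal C_1)_{\mathfrak m}$ on the curve $t_0=s_1$ is pulled back from $C$. Since $\mathrm{Sh}_{t,1}$ is quasi-compact, it is obtained by extension of scalars from an $\mathcal O_C$-module. By lemma 1.1.2, its $\varphi$-invariants form a constant sheaf $Q$. The centre of $G$ acts on the source of $\alpha$ by a character. So proposition 3.2.1 (iv) shows that $\alpha$ is $K^\times$-equivariant up to a character $\chi$, which is independent of the fixed points.

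If $w$ is distinct from the fixed points, then $\mathcal C_2$ vanishes. Hence
$$\mathcal H^2(\mathcal C_3)_{\mathfrak m}\to\mathcal H^2(\mathcal C)_{\mathfrak m}\to\mathcal H^2(\mathcal C_1)_{\mathfrak m}$$
is exact. Since $z_1$ is distinct from all the other points, the first term is isomorphic to $\sigma^*\mathcal H^2(\mathcal C)_{\mathfrak m}$ on a neighbourhood in $(Z^\times)^{2d+1}$. The first map is an isomorphism off the collision loci, so it is injective by lemma 2.1.3. Applying $\natural$ gives the kernel. $\square$

By (c), the space $\mathrm{Hom}_\Gamma(\rho\otimes\rho',\chi)$ has dimension at most one. Let $\lambda$ span it, allowing $\lambda=0$, and put
$$\Theta=\ker\lambda\subset\rho\otimes\rho' .$$
Suppose that, away from the fixed points, the source of $\alpha$ has the form $\rho(w)\otimes\rho'(w)\otimes M_1$ with $M_1$ constant. By lemma 1.1.1 (ii), $\alpha$ is then given there by a single $\Gamma$-equivariant linear map, and
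$$\ker\alpha\supset\Theta\otimes M_1 . \tag{4.2.2}$$

**(4.3)** The middle cell gives the matching upper bound.

Fix distinct $C$-points $y_2,\dots,y_d,z_2,\dots,z_d$; there are none if $d=1$. In this subsection all other points are kept away from these. Let $M'$ be the tensor product of $M$ with the fibres of $\rho'$ and $\rho$ at the fixed points. We trivialise $\rho$ and $\rho'$ on a finite Galois cover of $\mathrm{Div}$.

Let $E\subset\rho\otimes\rho'\otimes M'$ be the stalk of $\mathcal V$ at a point where $z_1=y_1$. By lemma 4.2.1 and (4.2.2), it is independent of the position of this point, and
$$E\supset\Theta\otimes M'.$$

Put $A=\rho\otimes\rho\otimes\rho'\otimes M'$, the first three factors being the fibres at $z_0$, $z_1$ and $y_1$. The transposition $\sigma$ acts on $A$ by interchanging the first two factors and applying $a$. We let $(g,h)\in\Gamma\times\Gamma$ act on $A$ by $g\otimes g\otimes h\otimes1$. Finally, put
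$$A_0=(\rho\otimes E)\cap\sigma(\rho\otimes E).$$

**Lemma 4.3.1.** *There is a linear map $\gamma:A\to A$ and a character $\eta$ of $\Gamma$ such that*

*(i) $\gamma\circ(g,1)=\eta(g)\,(1,g)\circ\gamma$ for all $g\in\Gamma$;*

*(ii) $\gamma=1-\sigma$ on $A_0$.*

*Proof.* We work with the three coordinates $(t_0,t_1,s_1)$. Let $\Lambda$ be the locus $t_0=t_1$, and let $\Lambda^\circ$ be its open subset where $z_0\ne y_1$. Let $\tau$ be the involution of $\Lambda$ that interchanges $t_0=t_1$ with $s_1$.

Put $\mathcal B=\mathcal H^2(\mathcal C_2)_{\mathfrak m}|_\Lambda$. Proposition 3.2.1 (iii) gives an isomorphism $\tau^*\mathcal B\cong\mathcal B$, which is the identity at the fixed points of $\tau$. On $\Lambda^\circ$ we have $\mathcal C_1=0$, so $\mathcal C=\mathcal C_{\ge2}$, and we obtain a map
$$\beta:A=\mathcal H^2(\mathcal C)^\natural\to\mathcal B .$$

*Step 1: we construct a map $\nu$, defined on all of $\mathcal B|_{\Lambda^\circ}$, with $\nu\beta=1-\sigma$.*

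Work on the étale site of the open set where $y_1$ differs from both $z_0$ and $z_1$. Let $\Delta$ be the collision locus $z_0=z_1$ in this set, and let $j$ be the inclusion of its complement. There is a $\sigma$-equivariant exact sequence of local cohomology sheaves
$$\mathcal H^2(\mathcal C_3)\to R^2j_*j^*\mathcal C_3\xrightarrow{\ \partial\ }\mathcal H^3_\Delta(\mathcal C_3)\to\mathcal H^3(\mathcal C_3).$$
Restrict it to $\Lambda^\circ$, which $\sigma$ fixes pointwise. By proposition 3.2.1 (ii), $\sigma$ acts trivially on the two outer terms. So for a local section $b$ of the third term we may write $(1-\sigma)b=\partial f$, and then $\tfrac12(1-\sigma)f$ depends only on $b$. This defines a map from the third term to the second. It sends $\partial f$ to $(1-\sigma)f$.

On our open set, $\mathcal C_2$ is the cone of $\mathcal C_3\to\mathcal C$, and it is supported on $\Delta$. Thus $j^*\mathcal C_3=j^*\mathcal C$, and there is a connecting map $\mathcal H^2(\mathcal C_2)\to\mathcal H^3_\Delta(\mathcal C_3)$. With the appropriate sign, its composite with $\mathcal H^2(\mathcal C)\to\mathcal H^2(\mathcal C_2)$ is restriction to the complement of $\Delta$ followed by $\partial$.

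Compose the connecting map, the map just defined, and the edge map to $j_*j^*\mathcal H^2(\mathcal C)$. After localising, we obtain
$$\nu:\mathcal B\to j_*j^*\big(\mathcal H^2(\mathcal C)_{\mathfrak m}\big)\big|_{\Lambda^\circ},\qquad \nu\beta=1-\sigma .$$
The construction is functorial, so $\nu$ commutes with $\varphi$, with the Hecke operators, and with the group actions.

*Step 2: we define $\gamma$ and prove (i).*

Consider the composite on $\Lambda^\circ$
$$\gamma=\nu\circ\tau^*\beta,$$
whose source is $\tau^*A$. Its image is killed by $\varphi-1$ and by $\mathfrak m$. Since $H$ is admissible, finitely many elements of $\mathfrak m$ suffice to cut out $H[\mathfrak m]$. Hence the image lies in $j_*j^*A$, which equals $A$ by lemma 1.1.1 (i).

By proposition 3.2.1 (iv), the map $\gamma:\tau^*A\to A$ is equivariant for $K^\times\times K^\times$ up to a character. By lemma 1.1.1 (ii), it is given by a linear map that commutes with monodromy up to a character. Monodromy in the variable $y_1$ acts on the source by $(g,1)$, and on the target by $(1,g)$. This is (i).

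*Step 3: we prove (ii).*

Let $P$ be a $C$-point with $t_0=t_1=s_1$, and let $\omega\in A_0$. Since $\omega\in\rho\otimes E$, it is a germ of $\mathcal H^2(\mathcal C)^\natural$ at $P$. It extends to a section near $P$, constant in our trivialisation.

Restrict this section to the curve through $P$ on which $t_0=s_1$ varies and $t_1$ is fixed. Since $\omega\in\sigma(\rho\otimes E)$, lemma 4.2.1 shows that $\alpha(\omega)$ vanishes wherever $z_0\neq z_1$. The target of $\alpha$ is locally constant, so $\alpha(\omega)$ vanishes at $P$ too.

Consequently the germ $\omega$ lifts to $\mathcal H^2(\mathcal C_{\ge2})_{\mathfrak m}$. The image of such a lift is a section $b$ of $\mathcal B$ near $P$ which agrees with $\beta(\omega)$ on $\Lambda^\circ$. As $\tau$ fixes $P$ and acts trivially on the stalk there, we have $\tau^*b=b$ near $P$. At nearby points of $\Lambda^\circ$ this reads
$$(\tau^*\beta)(\omega)=\beta(\omega).$$
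Applying $\nu$ gives $\gamma(\omega)=(1-\sigma)\omega$. $\square$

**Proposition 4.3.2.** *Suppose that $M\ne0$. Then $a=1$, the pairing $\lambda$ is perfect, and $E=\Theta\otimes M'$.*

*Proof.* Suppose that $m'=(1-a)m$ is non-zero for some $m\in M'$. Let $e\in\rho$ and $g\in\Gamma$. As $\rho'$ has dimension three, there is a non-zero $e'\in\rho'$ with $\lambda(e,e')=\lambda(ge,e')=0$. Both $e\otimes e\otimes e'\otimes m$ and $ge\otimes ge\otimes e'\otimes m$ then lie in $A_0$. Lemma 4.3.1 gives
$$ge\otimes ge\otimes e'\otimes m'=\eta(g)\,e\otimes e\otimes ge'\otimes m' .$$
So $ge$ is proportional to $e$, for all $g$ and $e$. This is absurd, and hence $a=1$.

Next suppose that
$$\rho\otimes\rho'_0\otimes m\subset E \tag{4.3.3}$$
for some non-zero subrepresentation $\rho'_0\subset\rho'$ and some non-zero $m\in M'$. Then $\rho\otimes\rho\otimes\rho_0'\otimes m$ lies in $A_0$ and is stable under $\Gamma\times\Gamma$. Its image under $1-\sigma$ is $\wedge^2\rho\otimes\rho'_0\otimes m$. By lemma 4.3.1, the operators $(g,1)$ and $\eta(g)(1,g)$ agree on this image. They act on different tensor factors, so $\Gamma$ acts on $\wedge^2\rho$ by scalars. This is absurd, since $\wedge^2\rho$ is a twist of $\rho^\vee$. Thus (4.3.3) never holds.

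Taking for $\rho'_0$ the radical of $\lambda$ in $\rho'$, we see that $\lambda$ is perfect. If $E$ were larger than $\Theta\otimes M'$, then (4.3.3) would hold with $\rho_0'=\rho'$, because $\Theta$ has codimension one. $\square$

In particular, if $M\neq0$ then $\Theta\cong\mathrm{ad}^0\bar\rho\otimes\chi$.

**(4.4)** We can now compute $\mathcal V$ where the two divisors are equal.

**Theorem 4.4.1.** *Let $0\le m\le d$. At a geometric point where $y_i=z_i$ for $i\le m$, and there are no other coincidences,*
$$\mathcal V(y;z)=\bigotimes_{i\le m}\Theta(z_i)\otimes\bigotimes_{i>m}\big(\rho(z_i)\otimes\rho'(y_i)\big)\otimes M .$$
*Permutations of the $y_i$, and of the $z_i$, act on $\mathcal V$ by permuting the tensor factors, and trivially on $M$.*

*Proof.* We may assume that $M\ne0$. All transpositions of $z_0,\dots,z_d$ are conjugate to $\sigma$. So the last assertion follows from proposition 4.3.2 and its mirror image.

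The cases $m=0$ and $m=1$ of the formula are propositions 4.1.1 and 4.3.2. In general, a germ of $\mathcal V$ extends to a neighbourhood. For each $i\le m$, this neighbourhood contains points at which $y_i=z_i$ is the only coincidence. Hence the left-hand side is contained in the right-hand side.

We prove the reverse inclusion by induction on $m$. Apply lemma 4.2.1 with $y_i=z_i$ fixed for $2\le i\le m$. By the inductive hypothesis, the source of $\alpha$ has the form required for (4.2.2). That inclusion, combined with the description of $\ker\alpha$ in the lemma, gives the result. $\square$

**Corollary 4.4.2.** *Let $\pi_0$ be the kernel of a $G$-equivariant map between finite sums of copies of $\pi$. Then*
$$V(\pi_0)\cong\mathrm{ind}_K^{\otimes\mathbb Q_p}(\mathrm{ad}^0\bar\rho)\otimes\eta\otimes M_0$$
*for some character $\eta$ and some vector space $M_0$.*

*Proof.* If $M=0$ there is nothing to prove. Take $m=d$ in theorem 4.4.1, and recall the description of the cyclotomic curve in subsection 2.2. We find that the pull-back of $\mathcal V$ to this curve, over $C$, is the sheaf attached to $\mathrm{ind}_K^{\otimes\mathbb Q_p}(\Theta)\otimes M$. Proposition 2.2.1, together with lemma 1.1.1 (ii) for $\mathbb Q_p$, gives the result for $\pi$.

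By lemma 1.1.1 (ii), a $G$-equivariant map between sums of copies of $\pi$ acts on Whittaker sheaves through a linear map between the corresponding sums of copies of $M$. Since $\pi\mapsto\mathcal V_\pi$ is left exact, we may take $M_0$ to be its kernel. $\square$

## 5. Definite unitary groups

**(5.1)** Automorphic forms on $\mathbf U$ occur in the cohomology of $\mathrm{Sh}$, through the supersingular locus at an inert prime. We use the following result ([XZ]; see also [LTXZZ, §4 and app. B]).

*Let $\mathfrak l$ be a place of $L^+$ that is inert in $L$, and of degree one over an odd prime $l\ne p$ unramified in $L$. Let $U$ be a neat level, hyperspecial above $l$. The irreducible components of the supersingular locus of $\mathrm{Sh}_U$ at $\mathfrak l$ are curves, indexed by $\mathbf U(L^+)\backslash\mathbf U(\mathbb A_f)/U$, compatibly with changes of level and Hecke correspondences away from $l$. Their intersection matrix is a spherical Hecke operator at $\mathfrak l$. Its eigenvalue on an unramified representation whose base change has Satake parameters $\mu,1,\mu^{-1}$ is $l^2(\mu+\mu^{-1}-2)$.*

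**Proposition 5.1.1.** *If $U^v$ is neat, then $S(U^v)_{\mathfrak m}$ is a direct summand of $H$, equivariantly for $G$ and the Hecke algebra.*

*Proof.* By (b) and the Chebotarev density theorem, we may choose $\mathfrak l$ as above so that the Frobenius of the place of $L$ above $\mathfrak l$ has at least two distinct eigenvalues in $\bar r$. We omit the places above $l$ from the Hecke algebra.

Trivialise the Tate twist. Cycle classes of the components, and restriction to the components, give equivariant maps
$$S(U^v)_{\mathfrak m}\to H\to S(U^v)_{\mathfrak m},$$
whose composite is the intersection operator.

At each finite level, the eigenvalues of this operator lift to eigenvalues on automorphic forms whose Galois representations lift $\bar r$. For such a form, the Frobenius eigenvalues are proportional to $\mu,1,\mu^{-1}$. By our choice of $\mathfrak l$, the unit $\mu$ is not congruent to $1$. Hence the composite is invertible. $\square$

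**Theorem 5.1.2.** *Let $p$ be odd, and let $L$, $v$, $K$ and $\mathbf U$ be as in the introduction. Let $\bar r:G_L\to \mathrm{GL}_3(\mathbb F)$ be absolutely irreducible and satisfy* (a), (b) *and* (c). *For every level $U^v$ there are a character $\eta$ and a vector space $M$ such that*
$$V\big(S(U^v)[\mathfrak m]\big)\cong\mathrm{ind}_K^{\otimes\mathbb Q_p}(\mathrm{ad}^0\bar\rho)\otimes\eta\otimes M .$$

*Proof.* Choose a neat open normal subgroup $U_1^v\subset U^v$, and form $\pi$ at level $U_1^v$. By proposition 5.1.1 and (3.1.2), the space $S(U^v_1)[\mathfrak m]$ is a direct summand of $\pi^{\oplus3}$. The space $S(U^v)[\mathfrak m]$ consists of its invariants under the finite group $U^v/U_1^v$. So corollary 4.4.2 applies. $\square$

**(5.2)** It remains to compare this with the conjecture.

**Corollary 5.2.1.** *In the situation of theorem 5.1.2, suppose that $K$ is Galois over $\mathbb Q_p$, for instance unramified. Then for no $m\ge1$ is $V(S(U^v)[\mathfrak m])$ isomorphic to a twist of*
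$$\mathrm{ind}_K^{\otimes\mathbb Q_p}(\bar\rho\otimes\wedge^2\bar\rho)^{\oplus m},$$
*even after semisimplification. Thus* [BHHMS1, conj. 2.1.3.1] *fails whenever $S(U^v)[\mathfrak m]\neq0$.*

*Proof.* Suppose that there is such an isomorphism. Then $M$ is finite dimensional, and $8^d\dim M=9^dm$. Let $B$ be the tensor induction of $\bar\rho\otimes\bar\rho^\vee$. In the Grothendieck group, $8^d[B]$ equals $9^d$ times the class of a twist of the tensor induction of $\mathrm{ad}^0\bar\rho$. So $[B]$ is divisible by $9^d=\dim B$. Hence all the composition factors of $B$ are equal to a single character.

Since $K$ is Galois, $B|_\Gamma$ is the tensor product of the conjugates of $\bar\rho\otimes\bar\rho^\vee$, and so it contains $\bar\rho\otimes\bar\rho^\vee$. Therefore $\bar\rho\otimes\bar\rho^\vee$ is unipotent, and the three composition factors of $\bar\rho$ are equal to a single character. A non-zero map from a one-dimensional quotient of $\bar\rho$ to a one-dimensional subrepresentation then contradicts (c). $\square$

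We finish with examples. Take $p=11$, and let $K$ be any unramified extension of $\mathbb Q_{11}$, possibly $\mathbb Q_{11}$ itself. Choose a cyclic totally real field $L^+\ne\mathbb Q$ with completion $K$ above $11$. Let $L$ be its compositum with an imaginary quadratic field in which $11$ splits. Put
$$\bar r=\mathrm{Sym}^2H^1\big(X_0(11)_{\overline{\mathbb Q}},\mathbb F_{11}\big)\big|_{G_L}.$$

The mod $11$ representation of $X_0(11)$ is surjective and ramified only at $11$, so the field that it cuts out is linearly disjoint from $L$. Thus $\bar r$ is absolutely irreducible. Elements acting on $H^1$ by $\mathrm{diag}(2,2^{-1})$ give (a) and (b).

The curve has split multiplicative reduction at $11$, with discriminant of valuation $5$. Hence $\bar\rho$ is uniserial. It is generated by an eigenvector of an inertia element that has three distinct eigenvalues. This gives (c).

By the symmetric square lifting, soluble base change, and descent to $\mathbf U$, the representation $\bar r$ comes from an automorphic representation of $\mathbf U$ of trivial weight that is Steinberg at $v$. So for small $U^v$, the space $S(U^v)[\mathfrak m]$ contains a non-zero Iwahori-fixed vector $w$ that is fixed by the Hecke operator of $\xi(p)$. In the notation of subsection 2.2, this says that $Xw=0$ and $X^{p-1}Fw=w$. The module $\mathbb F[[X]][F]w$ is therefore good and infinite dimensional, and so $V(S(U^v)[\mathfrak m])\ne0$.

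In these examples, then, $V(S(U^v)[\mathfrak m])$ is a non-zero sum of copies of a twist of the $8^d$-dimensional representation $\mathrm{ind}_K^{\otimes\mathbb Q_p}(\mathrm{ad}^0\bar\rho)$.
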